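\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[top=1in, bottom=1in, left=0.9in, right=0.9in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\JJ}{\mathcal{J}}
\renewcommand{\a}{\mathfrak{a}}
\renewcommand{\b}{\mathfrak{b}}
\renewcommand{\c}{\mathfrak{c}}
\newcommand{\p}{\mathfrak{p}}
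\newcommand{\q}{\mathfrak{q}}
\renewcommand{\d}{\mathbf{d}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\Val}{\operatorname{Val}}
\newcommand{\lct}{\operatorname{lct}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\reg}{\operatorname{reg}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\HF}{\operatorname{HF}}
\newcommand{\gen}[1]{\langle #1\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{A Cayley-Bacharach theorem for arbitrary finite sets of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finite subset of complex projective space which satisfies the B\'ezout inequalities of a complete intersection has regularity at most that of the complete intersection, with no assumption on its equations. This follows from a sharp Reider-type criterion for separating points by adjoint linear systems, valid on smooth projective varieties of every dimension.
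\end{abstract}

\maketitle

\section{Introduction}

We work over $\CC$, and varieties are reduced and irreducible. Eight points of $\PP^2$ impose independent conditions on cubics, unless five of them lie on a line or all of them lie on a conic. When the points belong to a transverse intersection of two cubics, B\'ezout's theorem rules out both exceptions, and one obtains the classical theorem on the ninth point. In this proof the two cubics serve only to bound the number of points on other curves. The same holds for plane curves of any degree, by the work of Ellia and Peskine \cite{EP}, or by Reider's method \cite{Reider,LazLect}.

Eisenbud, Green and Harris conjectured a sharp Cayley-Bacharach theorem for complete intersections in $\PP^n$ \cite[Conjecture CB12]{EGH}. It was proved in $\PP^3$ by Geramita and Kreuzer \cite{GK}, and Caviglia and De Stefani obtained a weaker bound in all dimensions \cite{CDS}. In characteristic zero the conjecture now follows from the proof of the Eisenbud-Green-Harris conjecture on Hilbert functions in the preprint \cite{OAI-EGH}. All these results start from a regular sequence in the ideal of the points. They leave open the geometric question which is answered in the plane by \cite{EP}: why does a given finite set fail to impose independent conditions? We show that in every dimension the reason is that too many of its points lie on some subvariety.

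Let $\d=(d_1,\ldots,d_n)$ be a sequence of positive \emph{real} numbers. We say that a finite set $Z\subseteq\PP^n$ \emph{satisfies the B\'ezout inequalities for $\d$} if
\[
|Z\cap Y|\leq d_1\cdots d_k\,\deg(Y)
\]
for all $1\leq k\leq n$ and all subvarieties $Y\subseteq \PP^n$ of dimension $k$. Subsets of a complete intersection of degrees $d_1\geq\cdots\geq d_n$ have this property. Let $S=\CC[x_0,\ldots,x_n]$, and recall that $\reg(S/I_Z)$ is the least degree in which $Z$ imposes independent conditions.

\begin{theoremx}[see Theorem \ref{THM Pn}]\label{THMX Pn}
If a non-empty finite set $Z\subseteq\PP^n$ satisfies the B\'ezout inequalities for $\d$, then
\[
\reg(S/I_Z)\leq\sum_{i=1}^n(d_i-1).
\]
\end{theoremx}

Equality holds for every reduced complete intersection of degrees $d_1\geq\cdots\geq d_n$. Since the $d_i$ need not be integers, the theorem can be optimized for any given $Z$. We obtain canonical real numbers $\delta_1\geq\cdots\geq\delta_n\geq1$ with product $|Z|$, defined by counting points on subvarieties, such that $\reg(S/I_Z)\leq\sum(\delta_i-1)$ (see Theorem \ref{THM structure}). It also follows that, for reduced sets, the bound of \cite[Conjecture CB12]{EGH} is a consequence of the B\'ezout inequalities alone (see Corollary \ref{Corollary CB}). To give an example, if $Z$ fails to impose independent conditions in degree $m$, then either $|Z|\geq 2^{m+1}$, or some variety $Y$ contains more than $2^{\dim Y}\deg(Y)$ points of $Z$.

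Theorem \ref{THMX Pn} is the case $X=\PP^n$ of our main result.

\begin{theoremx}[see Theorem \ref{THM adjoint}]\label{THMX adjoint}
Let $X$ be a smooth projective variety of dimension $n$, let $H$ be an ample divisor, and let $Z\subseteq X$ be a finite set. Assume that $d_1,\ldots,d_n$ are positive real numbers such that
\begin{equation}\label{Bezout}
|Z\cap Y|\leq d_1\cdots d_k\,(H^k\cdot Y)
\end{equation}
for all subvarieties $Y\subseteq X$ of dimension $k\geq1$. If $L$ is a divisor and $L-(d_1+\cdots+d_n)H$ is ample, then $Z$ imposes independent conditions on $H^0(X,K_X+L)$.
\end{theoremx}

The coefficient $d_1+\cdots+d_n$ is optimal on every $X$ (see Remark \ref{Remark sharp}). On surfaces, statements of this kind come from Bogomolov's inequality for bundles of rank two \cite{Reider,LazLect}. In higher dimension, the criterion of Angehrn and Siu \cite{AS} separates $\ell$ points provided $(L^k\cdot Y)^{1/k}>n(n+2\ell-1)/2$ for all $Y$. For a single point their bound was improved by Helmke \cite{Helmke}, among others. Recently Han obtained a linear bound in Fujita's freeness conjecture \cite{Han}, and the conjecture itself was proved in the preprint \cite{OAI-F}. The case $|Z|=1$ of Theorem \ref{THMX adjoint} contains that result, as well as its stronger numerical form (see Remark \ref{Remark Fujita}).

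Our last theorem concerns the speciality index $e(C)=\max\{j\mid H^1(\OO_C(j))\ne0\}$ of a curve. It extends to $\PP^r$ the inequality proved by Gruson and Peskine in $\PP^3$ \cite{GP}.

\begin{theoremx}[see Theorem \ref{THM speciality}]\label{THMX speciality}
Let $C\subseteq\PP^r$ be an integral curve of degree $s_1$ which, for $2\leq i\leq r-1$, lies on no variety of dimension $i$ and degree less than $s_i$. If $s_i\geq s_{i+1}^2$ for $1\leq i\leq r-2$, then
\[
e(C)\leq\frac{s_1}{s_2}+\cdots+\frac{s_{r-2}}{s_{r-1}}+s_{r-1}-(r+1).
\]
\end{theoremx}

Under stronger growth assumptions, Di Gennaro and Franco proved this for $r\leq5$, and for all $r$ when each $s_{i+1}$ divides $s_i$. In the remaining cases their bound has an additional positive term, which they expected to be unnecessary \cite[Theorem B and Proposition 1]{DGF}.

To prove Theorem \ref{THMX adjoint} we cut down log canonical centers until they are points, and we specialize from general points of each center, as in \cite{AS}. The difference is that no divisor is fixed before the last step. Each step adds an average over a basis of sections, and the basis may be changed later. As a result, the singularities produced at earlier steps can be moved to general points of the new center, and its multiplicity never enters. We measure them with one number $\theta\in[0,1]$, a weighted relative of Helmke's local discrepancy \cite{Helmke}. The key point is that $\theta$ is preserved when the dimension of the center drops.

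Averages over bases were introduced by Fujita and Odaka \cite{FO}, and bases adapted to two filtrations are used as in \cite{AZ}. The use of the summation formula to add valuations is due to Xu and Zhuang \cite{XZ}. We understand that optimizing over bases and valuations is also the idea behind \cite{OAI-F}, and this influenced our approach. No result of \cite{OAI-EGH} or \cite{OAI-F} is used.

\section{Valuations and bases of sections}\label{Section valuations}

In this section we introduce the functions on valuations which take the place of divisors in the proof, and we establish their formal properties.

\begin{notation}\label{Notation}
Let $X$ be a smooth projective variety of dimension $n\geq1$, let $H$ be a very ample divisor, and let $Z\subseteq X$ be a non-empty finite set. Choose $x_0\in H^0(X,H)$ vanishing at no point of $Z$. Let $U=\{x_0\ne0\}$, with coordinate ring $R$, and set $R_m=x_0^{-m}H^0(X,mH)\subseteq R$. For an ideal $\a\subseteq R$, we let $\deg(\a)$ be the least $m\geq0$ such that $\a\cap R_m$ generates $\a$. We write $I(Y)\subseteq R$ for the ideal of a closed set $Y\subseteq U$.
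\end{notation}

By a \emph{valuation} we mean a quasi-monomial valuation with center on $U$, possibly trivial. Thus $u$ is monomial, with weights $\alpha_i\geq0$, with respect to divisors $E_i$ which cross normally at some point of a smooth birational model $U'\to U$. Its log discrepancy is $A(u)=\sum\alpha_iA(E_i)$, where $A(E_i)=1+\ord_{E_i}(K_{U'/U})$. Its \emph{center} is the subvariety of $U$ with ideal $\{f\in R\mid u(f)>0\}$. We set $u(\a)=\min\{u(f)\mid f\in\a\}$, with $u(0)=\infty$. For a point $y\in U$, we let $\Val_y$ be the set of valuations whose center \emph{contains} $y$. They are non-negative on $\OO_{U,y}$.

Let $\pi\colon U'\to U$ be a log resolution of non-zero ideals $\a_1,\ldots,\a_q$, with normal crossing divisor $\sum E_i$. By \cite[Sections 3 and 5]{JM}, every valuation satisfies
\begin{equation}\label{retraction}
u(\a_j)=\sum_iu(E_i)\ord_{E_i}(\a_j)\qquad\text{and}\qquad A(u)\geq\sum_iu(E_i)A(E_i).
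\end{equation}
The zero locus of the multiplier ideal $\JJ(\prod\a_j^{\beta_j})$ is the union of the sets $\pi(E_i)$ for which $\sum_j\beta_j\ord_{E_i}(\a_j)\geq A(E_i)$. By \eqref{retraction}, it contains $y$ if and only if $\sum_j\beta_ju(\a_j)\geq A(u)$ for some non-trivial $u\in\Val_y$. Likewise, the log canonical threshold $\lct_y(\a)$ is the minimum of $A(u)/u(\a)$ over $u\in\Val_y$ with $u(\a)>0$. It is $0$ if $\a=0$, and $\infty$ if $\a$ does not vanish at $y$.

We will use the following three results.

\begin{itemize}
\item \emph{Summation formula} (\cite[Theorem 3.2]{Takagi}, \cite[Corollary 2]{JowMiller}). For $t>0$, the ideal $\JJ((\a_1+\cdots+\a_q)^t)$ is the sum of the ideals $\JJ(\prod\a_j^{\lambda_j})$ with $\lambda_j\geq0$ and $\sum\lambda_j=t$.
\item \emph{Semicontinuity} (\cite{DK,Mustata}). Let $P$ be a variety and $y\colon P\to U$ a morphism. Let $(\a_p)_{p\in P}$ be a \emph{family of ideals}, that is, the restrictions to the fibers of an ideal sheaf on $U\times P$. Then $\{p\mid\lct_{y(p)}(\a_p)\leq t\}$ is closed for every $t$.
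\item \emph{Nadel vanishing} (\cite[Section 9.4]{Laz}). Let $\b_j$ be non-zero ideal sheaves on $X$ such that $\b_j(m_jH)$ is globally generated. If $L-(\sum\beta_jm_j)H$ is ample, then $\OO_X(K_X+L)\otimes\JJ(\prod\b_j^{\beta_j})$ has no higher cohomology.
\end{itemize}

For a point $y\in U$ and ideals $\a_1,\ldots,\a_q$, possibly zero, define
\[
\Gamma_y(\a_1,\ldots,\a_q)=\{(a,x)\in\RR\times\RR^q\mid\text{some }u\in\Val_y\text{ has }A(u)\leq a\text{ and }u(\a_j)\geq x_j\text{ for all }j\}.
\]

\begin{lemma}\label{Lemma cones}
With the above notation, the following hold.
\begin{enumerate}[(a)]
\item The set $\Gamma=\Gamma_y(\a_1,\ldots,\a_q)$ is a convex polyhedral cone.
\item Given a morphism $y\colon P\to U$ and families of ideals $(\a_{j,p})_{p\in P}$, let $\Gamma_p=\Gamma_{y(p)}(\a_{1,p},\ldots,\a_{q,p})$. There are only finitely many distinct cones $\Gamma_p$, and $\{p\mid(a,x)\in\Gamma_p\}$ is closed for each $(a,x)$.
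\end{enumerate}
\end{lemma}

\begin{proof}
Given a non-zero rational vector $x\geq0$, choose $M>0$ such that $e_j=M/x_j$ is an integer whenever $x_j>0$. The definitions give
\begin{equation}\label{lct}
(a,x)\in\Gamma\iff\lct_y\Big(\sum_{x_j>0}\a_j^{e_j}\Big)\leq a/M.
\end{equation}

(a) Zero ideals impose no condition, so we discard them and take a log resolution. Write $E_I=\bigcap_{i\in I}E_i$. By \eqref{retraction}, $\Gamma$ is the union, over the sets $I$ with $y\in\pi(E_I)$, of the rational polyhedral cones
\begin{equation}\label{union}
\Big\{(a,x)\ \Big|\ \text{some }\alpha\in\RR_{\geq0}^I\text{ has }\sum_i\alpha_iA(E_i)\leq a\text{ and }\sum_i\alpha_i\ord_{E_i}(\a_j)\geq x_j\text{ for all }j\Big\}.
\end{equation}
It remains to show that $\Gamma$ is closed under addition. It is enough to consider rational points $(a',x'),(a'',x'')\in\Gamma$ with $x',x''\geq0$ and $x=x'+x''\ne0$. Define $M$ and $e_j$ from $x$ as above, and let $0<t<\lct_y(\sum\a_j^{e_j})$. By the summation formula, there are $\lambda_j\geq0$ with sum $t$ such that $\JJ(\prod\a_j^{e_j\lambda_j})$ does not vanish at $y$. Therefore $\sum e_j\lambda_jx_j'\leq a'$ and $\sum e_j\lambda_jx_j''\leq a''$. Adding these inequalities gives $Mt\leq a'+a''$. Thus $(a'+a'',x)\in\Gamma$ by \eqref{lct}.

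(b) By Noetherian induction, the first claim follows once we know that $\Gamma_p$ is constant on a dense open subset of $P$. We may assume that $P$ is smooth and that none of the families is zero. Take a log resolution of the families on $U\times P$. By generic smoothness, over a dense open subset of $P$ it restricts to a log resolution on each fiber, with the same multiplicities and discrepancies. After shrinking further, the collection of sets $I$ with $(y(p),p)\in\pi(E_I)$ does not depend on $p$, and we conclude by \eqref{union}.

For rational $(a,x)$, the second claim follows from \eqref{lct} and semicontinuity. In general, $(a,x)\in\Gamma_p$ if and only if $\Gamma_p$ contains all rational $(a',x')$ with $a'>a$ and $x_j'<x_j$.
\end{proof}

A \emph{filtration} of a finite-dimensional vector space $V$ is a function $\lambda\colon V\smallsetminus\{0\}\to\RR$ such that each set $\{\lambda\geq c\}\cup\{0\}$ is a subspace. A basis is \emph{adapted} to $\lambda$ if each of these subspaces is spanned by basis vectors. Among all bases $s_1,\ldots,s_N$, the adapted ones maximize $\sum\lambda(s_j)$. Any two filtrations have a common adapted basis, by the Bruhat decomposition.

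We need to treat all points of $Z$ at once. For $\yy=(y_z)_{z\in Z}\in U^Z$ let $\Val_\yy=\prod_z\Val_{y_z}$, and write $\Val_Z$ when $y_z=z$ for all $z$. For $\uu=(u_z)\in\Val_\yy$ we set
\[
A(\uu)=\max_zA(u_z)\qquad\text{and}\qquad\uu(\a)=\min_zu_z(\a).
\]

\begin{definition}\label{Defn system}
A \emph{block} is a non-zero finite-dimensional subspace $V\subseteq R/\q$, for some ideal $\q$. For an element or a subspace $s$ of $V$, let $\gen{s}\subseteq R$ be the preimage of the ideal it generates in $R/\q$. For $0\ne s\in V$, let $\deg(s)$ be the least $m$ such that $s$ has a representative in $R_m$. Both $s\mapsto\uu(\gen s)$ and $s\mapsto-\deg(s)$ are filtrations of $V$. With $N=\dim V$, we set
\[
S_V(\uu)=\frac1N\max\sum_{j=1}^N\uu(\gen{s_j}),\qquad\cost(V)=\deg(\q)+\frac1N\min\sum_{j=1}^N\deg(s_j),
\]
where the maximum and the minimum are taken over all bases of $V$.

A \emph{system} is a finite formal sum $\Psi=\sum\gamma_iV_i$ of blocks, with real $\gamma_i\geq0$. We set
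\[
\Psi(\uu)=\sum\gamma_iS_{V_i}(\uu)\qquad\text{and}\qquad\cost(\Psi)=\sum\gamma_i\cost(V_i).
\]
The system is \emph{log canonical} if $\Psi(\uu)\leq A(\uu)$ for all $\uu\in\Val_Z$. In this case, we call $\vv\in\Val_Z$ \emph{extremal} if $\Psi(\vv)=A(\vv)$.
\end{definition}

\begin{lemma}\label{Lemma sum}
Let $\uu,\vv\in\Val_\yy$, and fix finitely many blocks $V$ and ideals $\b$. There exists $\uu'\in\Val_\yy$ such that, for all these $V$ and $\b$ and for all $z\in Z$,
\[
A(\uu')\leq A(\uu)+A(\vv),\qquad S_V(\uu')\geq S_V(\uu)+S_V(\vv),\qquad u_z'(\b)\geq u_z(\b)+v_z(\b).
\]
\end{lemma}

\begin{proof}
In each block choose a basis adapted to both $\uu$ and $\vv$, and add the ideals $\gen s$ of the basis vectors to the list of ideals $\b$. By Lemma \ref{Lemma cones}(a), for each $z$ there is $u_z'\in\Val_{y_z}$ with $A(u_z')\leq A(u_z)+A(v_z)$ and $u_z'(\b)\geq u_z(\b)+v_z(\b)$ for all $\b$ in the list. In particular $\uu'(\gen s)\geq\uu(\gen s)+\vv(\gen s)$, and it suffices to average over each basis.
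\end{proof}

\begin{lemma}\label{Lemma threshold}
Let $\Psi$ be a log canonical system, and let $V$ be a block such that $S_V$ is not identically zero on $\Val_Z$. There exists $\gamma\geq0$ such that $\Psi+\gamma V$ is log canonical and has an extremal element $\uu$ with $S_V(\uu)>0$.
\end{lemma}

\begin{proof}
Let $\gamma\geq0$ be the infimum of $(A(\uu)-\Psi(\uu))/S_V(\uu)$ over all $\uu\in\Val_Z$ with $S_V(\uu)>0$. We must show that it is attained.

A choice of bases of $V$ and of the blocks of $\Psi$ gives ideals $\a_j=\gen{s_j}$ and a polyhedral cone $C=\bigcap_z\Gamma_z(\a_1,\ldots,\a_q)$. Let $\psi(x)$ and $\sigma(x)$ be the linear forms obtained from the sums defining $\Psi$ and $S_V$ by writing $x_j$ for $\uu(\a_j)$. If $(a,x)\in C$ and $\sigma(x)=1$, then a corresponding $\uu\in\Val_Z$ has $S_V(\uu)\geq1$, and
\begin{equation}\label{chain}
a-\psi(x)\geq A(\uu)-\Psi(\uu)\geq\gamma S_V(\uu)\geq\gamma.
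\end{equation}
Taking adapted bases and rescaling $\uu$, we see that the infimum of $a-\psi(x)$ over all such $C$ and $(a,x)$ is $\gamma$. Only finitely many cones $C$ occur, by Lemma \ref{Lemma cones}(b), and a linear function which is bounded below on a non-empty polyhedron attains its minimum. Hence equality holds throughout \eqref{chain} for some $\uu$.
\end{proof}

\begin{lemma}\label{Lemma closed}
Fix a system $\Psi$, a vector $w\in\RR^k$ and a number $B$. Consider the pairs $(\yy,t)\in U^Z\times R_1^k$ for which there exists $\uu\in\Val_\yy$ with
\[
u_z(t_i-t_i(y_z))\geq w_i\ \text{ for all $z$ and $i$},\qquad\text{and}\qquad A(\uu)-\Psi(\uu)\leq B.
\]
They form a Zariski closed set.
\end{lemma}

\begin{proof}
Ordering an adapted basis by decreasing value shows that $S_V(\uu)$ is the maximum of $\frac1N\sum_{j=1}^N\uu(\gen{F_j})$ over all complete flags $F_1\subset\cdots\subset F_N=V$. Let $\mathcal F$ be the product of the flag varieties of the blocks of $\Psi$, and let $\psi$ be the linear form obtained from $\Psi$ by writing $x_j$ for $\uu(\gen{F_j})$. For $p\in U^Z\times R_1^k\times\mathcal F$, let $\Gamma_{z,p}$ be the cone at $y_z$ of the ideals $\gen{F_j}$ and $(t_i-t_i(y_z))$. The set in question is the projection of
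\[
Q=\bigcup_{a-\psi(x)\leq B}\{p\mid(a,x,w)\in\Gamma_{z,p}\text{ for all }z\}.
\]
By Lemma \ref{Lemma cones}(b), each set in this union is closed. Since only finitely many tuples of cones occur, finitely many of these sets cover $Q$. Thus $Q$ is closed, and so is its projection because $\mathcal F$ is projective.
\end{proof}

\section{Log canonical centers and adjoint linear systems}\label{Section adjoint}

We now prove Theorem \ref{THMX adjoint}, keeping Notation \ref{Notation}. We first build a log canonical system of small cost which has an extremal element centered at the points of $Z$, and we then convert it into a multiplier ideal. The next definition records how singular a system can be made at arbitrary points of its centers.

\begin{definition}\label{Defn type}
Let $(Y_z)_{z\in Z}$ be subvarieties of $U$ with $z\in Y_z$, and let $k\geq1$, $\theta\geq0$ and $\kappa\geq1$. A system $\Psi$ has \emph{type $(k,\theta,\kappa)$ on $(Y_z)$} if, for all $\yy\in\prod Y_z$, $t\in R_1^k$ and $w\in\RR_{\geq0}^k$, there exists $\uu\in\Val_\yy$ such that
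\begin{equation}\label{weights}
u_z(t_i-t_i(y_z))\geq w_i\quad\text{for all $z$ and $i$},
\end{equation}
and
\begin{equation}\label{type}
A(\uu)-\Psi(\uu)\leq\kappa\big(|w|-k(\theta\,w_1\cdots w_k)^{1/k}\big),\qquad\text{where }|w|=w_1+\cdots+w_k.
\end{equation}
\end{definition}

The parameter $\kappa$ only absorbs error terms, and it will stay close to $1$.

\begin{lemma}\label{Lemma type}
The following statements hold.
\begin{enumerate}[(a)]
\item The zero system has type $(n,0,1)$ when $Y_z=U$ for all $z$.
\item If $\Psi$ has type $(k,\theta,\kappa)$ on $(Y_z)$, then it has type $(k',\theta,\kappa)$ on $(Y_z')$ whenever $1\leq k'\leq k$ and $z\in Y_z'\subseteq Y_z$.
\item If $\Psi$ is log canonical and has type $(k,\theta,\kappa)$, then $\theta\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For general $(\yy,t)$, the functions $t_i-t_i(y_z)$ are local coordinates at each $y_z$, and the monomial valuations with weights $w$ have log discrepancy $|w|$. Lemma \ref{Lemma closed} gives the claim for all $(\yy,t)$.

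(b) Given $t_i$ and $w_i$ for $i\leq k'$, let $\eta=(\theta w_1\cdots w_{k'})^{1/k'}$. Set $t_i=0$ and $w_i=\eta$ for $k'<i\leq k$. Then $\theta w_1\cdots w_k=\eta^k$, so the right-hand side of \eqref{type} equals $\kappa(w_1+\cdots+w_{k'}-k'\eta)$.

(c) Taking $y_z=z$ and $w=(1,\ldots,1)$, we get $0\leq A(\uu)-\Psi(\uu)\leq\kappa k(1-\theta^{1/k})$.
\end{proof}

The following proposition is the inductive step. It shrinks at least one center, at a cost which is controlled by the increase of $\theta$.

\begin{proposition}\label{Prop step}
Assume \eqref{Bezout}, and let $\varepsilon>0$. Let $\Psi$ be a log canonical system with an extremal element $\vv$, and let $Y_z$ be the center of $v_z$. Suppose that $k=\max_z\dim Y_z\geq1$, and that $\Psi$ has type $(k,\theta,\kappa)$ on $(Y_z)$. Then there is a log canonical system $\Psi'$, with an extremal element $\vv'$, such that:
\begin{enumerate}[(i)]
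\item the center $Y_z'$ of $v_z'$ is contained in $Y_z$ for all $z$, and strictly so for some $z$;
\item $\Psi'$ has type $(k,\theta',\kappa')$ on $(Y_z)$, with $\theta\leq\theta'\leq1$ and $\kappa\leq\kappa'\leq(1+\varepsilon)\kappa$;
\item $\cost(\Psi')-\cost(\Psi)\leq(1+\varepsilon)\,\kappa\,k\,(d_1\cdots d_k)^{1/k}\big((\theta')^{1/k}-\theta^{1/k}\big)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the new block.} Let $Y$ be one of the centers of dimension $k$, and set
\[
Z_0=\{z\in Z\mid Y_z=Y\},\qquad\rho=|Z_0|,\qquad h=H^k\cdot\overline Y.
\]
Since $Z_0\subseteq Z\cap Y$, we have $\rho/h\leq d_1\cdots d_k$. Let $\p=\bigcap_{z\notin Z_0}I(Y_z)$, with $\p=R$ if $Z_0=Z$, and let $\q=\p\cap I(Y)$. Let $V_m$ be the image of $\p\cap R_m$ in $R/\q$, and let $N_m=\dim V_m$. Restriction to $Y$ is injective on $V_m$.

No other center contains $Y$, so there is $f\in\p\smallsetminus I(Y)$, say with $f\in R_e$. The restriction of $V_m$ to $Y$ lies between those of $fR_{m-e}$ and of $R_m$. Therefore $N_m=hm^k/k!+O(m^{k-1})$. A basis compatible with the chain $V_0\subseteq\cdots\subseteq V_m$ gives
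\[
\cost(V_m)\leq\deg(\q)+\frac1{N_m}\sum_{j=0}^{m-1}(N_m-N_j)=\frac{km}{k+1}+O(1).
\]
On the other hand,
\[
b_m:=\frac1{k+1}\Big(\frac{k!\,N_m}{\rho}\Big)^{1/k}=\Big(\frac h\rho\Big)^{1/k}\frac m{k+1}+O(1).
\]
We can thus fix $m$ so large that $V=V_m$, $N=N_m$ and $b=b_m$ satisfy
\begin{equation}\label{choice}
b-1\geq1/\varepsilon\qquad\text{and}\qquad\cost(V)\leq(1+\varepsilon)\,k\,(d_1\cdots d_k)^{1/k}(b-1).
\end{equation}

\emph{Step 2: the new type.} We claim that, for every $\gamma\geq0$, the system $\Psi+\gamma V$ has type $(k,\theta',\kappa+\gamma)$ on $(Y_z)$, where
\begin{equation}\label{theta}
(\kappa+\gamma)(\theta')^{1/k}=\kappa\theta^{1/k}+\gamma b.
\end{equation}
Fix $w$. If some $w_i$ is zero, the required inequality follows directly from \eqref{type}. So assume that $W=w_1\cdots w_k>0$. By Lemma \ref{Lemma closed} we may take $(\yy,t)$ general in $\prod Y_z\times R_1^k$. Then, for each $z\in Z_0$, the variety $Y$ is smooth at $y_z$, and the functions $t_i-t_i(y_z)$ are local coordinates on it. It suffices to find $\uu'\in\Val_\yy$ which satisfies \eqref{weights}, \eqref{type} and
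\begin{equation}\label{gain}
S_V(\uu')\geq kbW^{1/k}-|w|.
\end{equation}

For $0\ne s\in V$, expand $s|_Y$ in these coordinates at each $y_z$ with $z\in Z_0$. Let $\omega(s)$ be the least weight $w\cdot\alpha$ of a monomial which occurs in one of the expansions. This is a filtration of $V$. Let $s_1,\ldots,s_N$ be an adapted basis, with values $\lambda_1\leq\cdots\leq\lambda_N$. The subspace on which $\omega>\lambda_j$ has codimension at least $j$, and it is defined by the vanishing of the coefficients of weight at most $\lambda_j$. Hence
\[
j\leq\rho\cdot|\{\alpha\in\NN^k\mid w\cdot\alpha\leq\lambda_j\}|\leq\rho\,\frac{(\lambda_j+|w|)^k}{k!\,W}.
\]
The second inequality holds because the cubes $\alpha+[0,1]^k$ lie in the simplex $\{x\geq0\mid w\cdot x\leq\lambda_j+|w|\}$. Since $\frac1N\sum_{j=1}^Nj^{1/k}\geq\frac k{k+1}N^{1/k}$, we obtain
\begin{equation}\label{mean}
\frac1N\sum_{j=1}^N\lambda_j\geq kbW^{1/k}-|w|.
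\end{equation}

Let $\uu\in\Val_\yy$ satisfy \eqref{weights} and \eqref{type}. Observe that $\vv$ also belongs to $\Val_\yy$, because $y_z\in Y_z$. Choose $M>0$ with $Mv_z(I(Y_z))\geq\lambda_N$ for all $z$, and apply Lemma \ref{Lemma sum} to $\uu$ and $M\vv$. We get $\uu'\in\Val_\yy$ which satisfies \eqref{weights}, has $u_z'(I(Y_z))\geq\lambda_N$ for all $z$, and has
\[
A(\uu')-\Psi(\uu')\leq A(\uu)-\Psi(\uu)+M\big(A(\vv)-\Psi(\vv)\big)=A(\uu)-\Psi(\uu).
\]
Thus $\uu'$ satisfies \eqref{type}. If $z\notin Z_0$, then $\gen{s_j}\subseteq\p\subseteq I(Y_z)$. If $z\in Z_0$, then in $\OO_{U,y_z}$ the ideal $\gen{s_j}$ is contained in the ideal generated by $I(Y)$ and by the monomials in the $t_i-t_i(y_z)$ of weight at least $\lambda_j$. In both cases $u_z'(\gen{s_j})\geq\lambda_j$. Now \eqref{gain} follows from \eqref{mean}, and the claim is proved.

\emph{Step 3: the coefficient.} Since $b>1$, we have $\theta'>1$ for large $\gamma$, and then $\Psi+\gamma V$ is not log canonical by Lemma \ref{Lemma type}(c). In particular, $S_V$ is not identically zero on $\Val_Z$. Let $\gamma$ and $\uu^*$ be given by Lemma \ref{Lemma threshold}, and set $\Psi'=\Psi+\gamma V$ and $\kappa'=\kappa+\gamma$. Lemma \ref{Lemma type}(c) gives $\theta,\theta'\leq1$. By \eqref{theta},
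\[
0\leq\gamma(b-1)\leq\gamma\big(b-(\theta')^{1/k}\big)=\kappa\big((\theta')^{1/k}-\theta^{1/k}\big)\leq\kappa.
\]
Together with \eqref{choice}, this proves (ii) and (iii).

\emph{Step 4: the new centers.} We have $A(\vv)=\Psi(\vv)\leq\Psi'(\vv)\leq A(\vv)$, so $\vv$ is extremal for $\Psi'$. Lemma \ref{Lemma sum}, applied to $\uu^*$ and $\vv$, gives an extremal element $\vv'$ of $\Psi'$ with $S_V(\vv')>0$ and $v_z'(I(Y_z))>0$ for all $z$. The latter condition means that $Y_z'\subseteq Y_z$. By the former, some $0\ne s\in V$ has $\vv'(\gen s)>0$. For $z\in Z_0$, the function $s$ vanishes on $Y_z'$ but not on $Y=Y_z$, and (i) follows.
\end{proof}

\begin{corollary}\label{Corollary points}
Assume \eqref{Bezout}. For every $\varepsilon>0$ there is a log canonical system $\Psi$, with an extremal element $\vv$, such that the center of each $v_z$ is the point $z$, and
\[
\cost(\Psi)\leq(1+\varepsilon)^{n|Z|}(d_1+\cdots+d_n).
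\]
\end{corollary}

\begin{proof}
Start from the zero system and the trivial valuations, which have center $U$. The type is $(n,0,1)$ by Lemma \ref{Lemma type}(a). Apply Proposition \ref{Prop step} repeatedly, using Lemma \ref{Lemma type}(b) to pass to the new centers. The sum of their dimensions drops each time, so they are all points after at most $n|Z|$ steps.

Let $\varphi(x)=\max_{1\leq k\leq n}(x\,d_1\cdots d_k)^{1/k}$. Since
\[
k\,(d_1\cdots d_k)^{1/k}\big((\theta')^{1/k}-\theta^{1/k}\big)=\int_\theta^{\theta'}(x\,d_1\cdots d_k)^{1/k}\,\frac{dx}x,
\]
and the successive values of $\theta$ are non-decreasing in $[0,1]$, the total cost is at most $(1+\varepsilon)^{n|Z|}\int_0^1\varphi(x)\,dx/x$. If $\varphi(x)>\tau>0$, then $1/x<\prod_{i=1}^n\max(1,d_i/\tau)$. Hence the set of such $x\in(0,1]$ has measure at most $\sum_i\log\max(1,d_i/\tau)$ with respect to $dx/x$. Integrating over $\tau$, we conclude that
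\[
\int_0^1\varphi(x)\,\frac{dx}x\leq\sum_{i=1}^n\int_0^{d_i}\log(d_i/\tau)\,d\tau=d_1+\cdots+d_n.\qedhere
\]
\end{proof}

We are now ready to prove the main theorem.

\begin{theorem}\label{THM adjoint}
Let $H$ be an ample divisor on a smooth projective variety $X$ of dimension $n$, and let $Z\subseteq X$ be a finite set satisfying \eqref{Bezout}. If $L$ is a divisor such that $L-(d_1+\cdots+d_n)H$ is ample, then $H^0(X,K_X+L)\to H^0(Z,(K_X+L)|_Z)$ is surjective.
\end{theorem}

\begin{proof}
Replacing $H$ by a multiple and dividing the $d_i$ accordingly, we may assume that $H$ is very ample. Subsets of $Z$ satisfy \eqref{Bezout} as well. By induction on $|Z|$, it is then enough to find a section of $K_X+L$ which is non-zero at exactly one point of $Z\ne\emptyset$.

Take $\Psi$ and $\vv$ from Corollary \ref{Corollary points}, with $\varepsilon$ so small that $L-\cost(\Psi)H$ is ample, and rescale so that $A(\vv)=1$. In each block choose a basis adapted both to $\vv$ and to the degree. Let $\a_1,\ldots,\a_q$ be the ideals $\gen s$ of all the basis vectors. Let $c_j$ be the coefficient of the corresponding block divided by its dimension, and set $m_j=\deg(\a_j)$ and $x_j^*=\vv(\a_j)$. Since $\deg\gen s\leq\deg(\q)+\deg(s)$, we have
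\[
c\cdot m\leq\cost(\Psi)\qquad\text{and}\qquad c\cdot x^*=\Psi(\vv)=1.
\]

Consider the polyhedra $P_z=\{x\mid(1,x)\in\Gamma_z(\a_1,\ldots,\a_q)\}$. They all contain $x^*$, and $c\cdot x\leq1$ on their intersection because $\Psi$ is log canonical. By Farkas' lemma we can write $c=\sum_zc^z$, where $c^z\cdot x\leq c^z\cdot x^*$ for all $x\in P_z$. We have $c^z\geq0$, because $P_z$ is stable under decreasing the coordinates. The non-negative numbers $\mu_z=c^z\cdot x^*$ add up to $1$, so there is a point $z_0$ with $\mu_{z_0}>0$ and $c^{z_0}\cdot m\leq\mu_{z_0}(c\cdot m)$. The vector $\beta=c^{z_0}/\mu_{z_0}$ then satisfies $\beta\cdot m\leq\cost(\Psi)$, and
\begin{align}
\sum_j\beta_ju(\a_j)&\leq A(u)&&\text{for all }u\in\Val_{z_0},\label{lc}\\
\sum_j\beta_jv_z(\a_j)&\geq\beta\cdot x^*=1\geq A(v_z)&&\text{for all }z\in Z.\label{nonklt}
\end{align}

Let $\a_0=I(Z)$, $m_0=\deg(\a_0)$ and $\lambda=\vv(\a_0)$. We have $\lambda>0$, because each $v_z$ has center $z$. For $0\leq j\leq q$, extend $\a_j$ to the ideal sheaf on $X$ generated by the sections $x_0^{m_j}(\a_j\cap R_{m_j})$ of $m_jH$. For $0<\eta<1$, set
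\[
\JJ=\JJ\Big(\a_0^{\eta/\lambda}\prod_{j=1}^q\a_j^{(1-\eta)\beta_j}\Big).
\]
By \eqref{nonklt}, the zero locus of $\JJ$ contains $Z$. If $u\in\Val_{z_0}$ is non-trivial and its center has positive dimension, then $u(\a_0)=0$, and $(1-\eta)\sum\beta_ju(\a_j)<A(u)$ by \eqref{lc}. Hence $z_0$ is an isolated point of that zero locus.

For small $\eta$, the divisor $L-((1-\eta)\beta\cdot m+\eta m_0/\lambda)H$ is ample. By Nadel vanishing, every section of $K_X+L$ on the subscheme defined by $\JJ$ lifts to $X$. We lift one which is non-zero at $z_0$ and zero on all other connected components, and the proof is complete.
\end{proof}

\begin{remark}\label{Remark sharp}
Let $H$ be very ample, and let $Z$ be a transverse intersection of divisors in $|d_1H|,\ldots,|d_nH|$, where $d_1\geq\cdots\geq d_n$ are positive integers. Then \eqref{Bezout} holds, by the argument in Remark \ref{Remark isolated} below. By the residue theorem \cite{GH}, the set $Z$ does not impose independent conditions on $K_X+(d_1+\cdots+d_n)H$. So on no variety $X$ can the word ``ample'' in Theorem \ref{THM adjoint} be replaced by ``nef''.
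\end{remark}

\begin{remark}\label{Remark Fujita}
Let $Z$ be a single point $z$. The choice $d_1=\cdots=d_n=1$ shows that $K_X+mH$ is globally generated for $m\geq n+1$, which is the theorem of \cite{OAI-F}. More generally, suppose that $L$ is ample, that $L^n>n^n$, and that $L^k\cdot Y\geq n^k$ for every $k$-dimensional subvariety $Y$ through $z$. Taking $H=L$, $d_1=\cdots=d_{n-1}=1/n$ and $d_n=n^{n-1}/L^n$, we find that $K_X+L$ is generated at $z$. This is the numerical form of Fujita's conjecture considered in \cite{Helmke,Kawamata}.
\end{remark}

\section{B\'ezout inequalities and Cayley-Bacharach theorems in $\PP^n$}\label{Section Pn}

We now specialize to projective space. Throughout this section $Z$ is a non-empty finite set.

\begin{theorem}\label{THM Pn}
If $Z\subseteq\PP^n$ satisfies the B\'ezout inequalities for $\d$, then $\reg(S/I_Z)\leq\sigma=\sum_{i=1}^n(d_i-1)$.
\end{theorem}

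\begin{proof}
Let $H$ be a hyperplane and $m=\lfloor\sigma\rfloor$. Then $m+n+1>d_1+\cdots+d_n$, and Theorem \ref{THM adjoint} applies to $L=(m+n+1)H$, for which $K_{\PP^n}+L=mH$.
\end{proof}

Observe that the $d_i$ are not required to be ordered. The next definition selects a canonical sequence for any given set.

\begin{definition}\label{Defn degrees}
For $0\leq k\leq n$, let $D_k$ be the maximum of $|Z\cap Y|/\deg(Y)$ over all $k$-dimensional subvarieties $Y\subseteq\PP^n$. Thus $D_0=1$ and $D_n=|Z|$. Let $g$ be the least concave function on $[0,n]$ with $g(k)\geq\log D_k$ for all $k$. The \emph{B\'ezout degrees} of $Z$ are the numbers $\delta_k=\exp(g(k)-g(k-1))$, for $1\leq k\leq n$.
\end{definition}

\begin{theorem}\label{THM structure}
The B\'ezout degrees of any $Z\subseteq\PP^n$ satisfy
\[
\delta_1\geq\cdots\geq\delta_n\geq1,\qquad\delta_1\cdots\delta_n=|Z|,\qquad\reg(S/I_Z)\leq\sum_{i=1}^n(\delta_i-1).
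\]
Whenever $\delta_k>\delta_{k+1}$, some $k$-dimensional variety $Y$ contains exactly $\delta_1\cdots\delta_k\deg(Y)$ points of $Z$.
\end{theorem}

\begin{proof}
The function $g$ agrees with $\log D_k$ at $0$, at $n$, and at each of its corners. It is concave and bounded above by $g(n)=\log|Z|$, so its slopes are non-increasing and non-negative. Finally $D_k\leq\delta_1\cdots\delta_k$ for all $k$, so Theorem \ref{THM Pn} applies.
\end{proof}

\begin{remark}\label{Remark isolated}
Suppose that $Z$ consists of isolated points of the common zero locus of forms $F_1,\ldots,F_N$ of degrees $d_1\geq\cdots\geq d_N$. Then $Z$ satisfies the B\'ezout inequalities for $(d_1,\ldots,d_n)$. To see this, set $d_i=1$ for $i>N$. We show by induction on $k=\dim Y$ that $|Z\cap Y|\leq d_{j+1}\cdots d_{j+k}\deg(Y)$ whenever $F_1,\ldots,F_j$ vanish on $Y$. If $k\geq1$ and $Y$ meets $Z$, there is a least $i>j$ such that $F_i$ does not vanish on $Y$. The components of $Y\cap V(F_i)$ have total degree at most $d_i\deg(Y)$, and the inductive hypothesis applies to each of them.

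If $Z$ is a reduced complete intersection, then $V(F_{k+1},\ldots,F_n)$ has degree $d_{k+1}\cdots d_n$ and contains $Z$. Hence $D_k=d_1\cdots d_k$. The B\'ezout degrees are then the usual degrees, and equality holds in Theorem \ref{THM structure}.
\end{remark}

We next show that the B\'ezout inequalities suffice for the bound predicted in \cite[Conjecture CB12]{EGH}.

\begin{corollary}\label{Corollary CB}
Let $d_1\geq\cdots\geq d_n\geq1$ be integers, and let $Z\subseteq\PP^n$ satisfy the B\'ezout inequalities for $\d$. Assume that $Z$ fails to impose independent conditions in degree $m\geq0$. Then we can write $m+1=\sum_{i=1}^a(d_i-1)+c$ with $0\leq a<n$ and $0<c<d_{a+1}$, and
\[
|Z|\geq(c+1)\,d_1\cdots d_a.
\]
\end{corollary}

\begin{proof}
Theorem \ref{THM Pn} gives $m+1\leq\sigma$, so $a$ and $c$ exist. Let $e=|Z|/(d_1\cdots d_a)$. The set $Z$ satisfies the B\'ezout inequalities for $(d_1,\ldots,d_a,e,1,\ldots,1)$, since for $k>a$ they read $|Z\cap Y|\leq|Z|\deg(Y)$. By Theorem \ref{THM Pn} again, $m+1\leq\sum_{i=1}^a(d_i-1)+e-1$, that is, $e\geq c+1$.
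\end{proof}

\begin{example}
Let $\Gamma$ be a reduced complete intersection of degrees $\d$, and let $G$ be a form of degree $D<\sigma$ which does not vanish on all of $\Gamma$. By \cite{DGO}, the set $\Gamma\smallsetminus V(G)$ fails to impose independent conditions in degree $\sigma-D-1$. For $\d=(3,3,3,3)$ and $D=3$, Corollary \ref{Corollary CB} shows that this set has at least $18$ points. So a cubic through $64$ of the $81$ points of $\Gamma$ contains $\Gamma$. For $\d=(10,4,4,4)$ and $D=4$, the corresponding number is $521$. These are the optimal values, which also follow from \cite{OAI-EGH}; the values obtained in \cite{CDS} are $70$ and $532$.

The hypothesis of Corollary \ref{Corollary CB} is weaker than lying on a complete intersection. For instance, $d^2$ general points of $\PP^2$ satisfy the B\'ezout inequalities for $(d,d)$, but for $d\geq4$ they lie on no curve of degree $d$.
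\end{example}

Our final application uses the B\'ezout inequalities in all dimensions.

\begin{theorem}\label{THM speciality}
Let $r\geq3$, and let $s_1,\ldots,s_r$ be positive integers with $s_r=1$ and $s_i\geq s_{i+1}^2$ for all $i<r$. Let $C\subseteq\PP^r$ be an integral curve of degree $s_1$ which, for $2\leq i\leq r-1$, lies on no variety of dimension $i$ and degree less than $s_i$. Then $e(C)\leq\sum_{i=1}^{r-1}s_i/s_{i+1}-(r+1)$.
\end{theorem}

\begin{proof}
Let $K$ be an algebraic closure of the rational function field $\CC(h_0,\ldots,h_r)$. Let $\Lambda\subseteq\PP_K^r$ be the hyperplane defined by $\ell=\sum h_ix_i$, and let $Z=C\cap\Lambda$. This is a reduced set of $s_1$ points. As $K$ is isomorphic to $\CC$ as a field, Theorem \ref{THM Pn} is available in $\Lambda\cong\PP_K^{r-1}$. We claim that
\begin{equation}\label{flag}
|Z\cap Y|\leq\frac{s_1}{s_{k+1}}\deg(Y)\quad\text{for every $k$-dimensional subvariety }Y\subseteq\Lambda.
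\end{equation}
These are the B\'ezout inequalities for $d_i=s_i/s_{i+1}$. With $e=e(C)$, the exact sequence $0\to\OO_C(e)\to\OO_C(e+1)\to\OO_Z\to0$ shows that $Z$ fails to impose independent conditions in degree $e+1$. So the claim gives $e+2\leq\sum_{i=1}^{r-1}(d_i-1)$, as desired.

We prove \eqref{flag} by induction on $k$. It is clear for $k=0$ and for $k=r-1$. Suppose that it fails for some $Y$ of dimension $1\leq k\leq r-2$ and degree $b$, and set $s=s_{k+1}$. Then $b<s$. We will use that the forms of degree $b$ in $I_Y\subseteq K[x_0,\ldots,x_r]$ define $Y$ as a set and generate $I_Y$ at its generic point, as one sees by taking cones over $Y$.

We first show that $Z\subseteq Y$. If not, $Z\cap Y$ imposes fewer conditions than $Z$ in degree $b$. By the uniform position principle \cite[Chapter III, \S1]{ACGH}, subsets of $Z$ of the same cardinality have the same Hilbert function. It follows that $Z\cap Y$ imposes independent conditions in degree $b$. The $b$-th Veronese image of $Y$ has dimension $k$ and degree $b^{k+1}$, so it contains at most $b^{k+1}+k$ independent points. Since $s_1\geq s^{2^k}\geq s^{k+1}$, we get
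\[
|Z\cap Y|\leq b^{k+1}+k\leq b(b+1)^k\leq bs^k\leq bs_1/s,
\]
contrary to the choice of $Y$.

Next we lift $Y$ by differentiating with respect to the hyperplane, as is customary in lifting problems (see for instance \cite{Mezzetti}). Extend $\partial/\partial h_j$ to $K$, and consider the derivations $\xi_{ij}=x_i\,\partial/\partial h_j-x_j\,\partial/\partial h_i$ of $K[x_0,\ldots,x_r]$. They annihilate $\ell$ and $\CC[x_0,\ldots,x_r]$. Hence they preserve the ideal $(I_C,\ell)$, and also its radical $I_Z$. Let $G\in I_Y$ have degree $b$. Then $\xi_{ij}G$ has degree $b+1$ and vanishes on $Z$. If it did not vanish on $Y$, then $Z$ would lie on a union of $(k-1)$-dimensional varieties of total degree at most $b(b+1)<s^2\leq s_k$. By induction, this would force $|Z|<s_1$. Therefore $\xi_{ij}G\in I_Y$. Since such forms $G$ generate $I_Y$ generically, the derivations $\xi_{ij}$ preserve $I_Y$.

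Let $T\subseteq\PP_\CC^r$ be the variety with ideal $I_Y\cap\CC[x_0,\ldots,x_r]$. It contains $C$, and $Y\subseteq T\cap\Lambda$. Let $F_0\subseteq F$ be the fraction fields of the homogeneous coordinate rings of $T$ and of $Y$. The transcendence degree of $F$ over $\CC$ is $(r+1)+(k+1)$. Fix $i$ with $x_i\notin I_Y$. The $r$ derivations $\xi_{ij}$ with $j\ne i$ act on $F$ and vanish on $F_0$. They are linearly independent over $F$, as one checks on the elements $h_j$. Hence $F_0$ has transcendence degree at most $k+2$, that is, $\dim T\leq k+1$. As $\Lambda$ is generic, we get $\dim T=k+1\geq2$, and $T\cap\Lambda$ is integral by Bertini's theorem. Thus $T\cap\Lambda=Y$ and $\deg(T)=b<s_{k+1}$, which contradicts our assumption on $C$.
\end{proof}

\begin{remark}
When all the ratios $s_i/s_{i+1}$ are integers, smooth complete intersections of these degrees attain the bound of Theorem \ref{THM speciality}. We do not know whether complete intersections are the only cases of equality in Theorems \ref{THM Pn} and \ref{THM speciality}, nor whether the condition $s_i\geq s_{i+1}^2$ can be removed, as expected in \cite{DGF}. Our arguments also do not cover non-reduced schemes or fields of positive characteristic.
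\end{remark}

\end{document}
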